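\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\TW}{\mathrm{TW}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\fD}{\mathfrak D}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\allowdisplaybreaks

\begin{document}

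\begin{center}
{\large\bf Stein's method for the Tracy--Widom laws\\ and the largest eigenvalue of sample covariance matrices}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{5mm}

\begin{center}
\begin{minipage}{0.85\textwidth}\footnotesize
{\bf Abstract.} We solve a Stein equation for the Tracy--Widom law with any parameter $\beta>0$. As a result, the Kolmogorov distance between the largest point of a random configuration and this law is bounded \emph{linearly} by the defect in one loop equation, tested on a window of logarithmic size. We deduce the sharp rate $N^{-1/3+o(1)}$ for sample covariance matrices whose samples have dependent coordinates, including isotropic log-concave samples. The same mechanism shows that the edge and bulk loop equations characterize the $\mathrm{Airy}_\beta$ and $\mathrm{Sine}_\beta$ processes for every $\beta>0$, as conjectured by Bourgade and Huang.
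\end{minipage}
\end{center}

\vspace{4mm}
{\footnotesize\noindent\textit{} \\
\textit{MSC class 2020}: 60B20, 60F05, 62H10}

\section{Introduction and main results}

\subsection{Introduction and previous work}

Let $\xi_1,\dots,\xi_N$ be independent random vectors in $\R^M$ ($\beta=1$) or $\C^M$ ($\beta=2$) with $\E\,\xi_\mu\xi_\mu^*=I$. The largest eigenvalue $\lambda_1(H)$ of the sample covariance matrix
\[
H:=\frac1N\sum_{\mu=1}^N\xi_\mu\xi_\mu^*
\]
is the basic test statistic of principal component analysis. We keep $\gamma:=M/N$ in a compact subset of $(0,\infty)$ and set
\begin{equation}\label{scales}
E_+:=(1+\sqrt\gamma)^2,\qquad \ell:=(1+\sqrt\gamma)^{4/3}\gamma^{-1/6}N^{-2/3}.
\end{equation}
For Gaussian samples, $(\lambda_1(H)-E_+)/\ell$ converges to the Tracy--Widom law $\TW_\beta$ \cite{Joh,Johnstone}. El Karoui \cite{EK} and Ma \cite{Ma} determined the speed of this convergence. The limit is the same when all coordinates are independent \cite{PY}. In that case Schnelli and Xu \cite{SX}, improving the exponent $2/9$ of Wang \cite{Wang}, proved that for fixed $t_0\in\R$ and $\epsilon>0$, and large $N$,
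\begin{equation}\label{SX}
\sup_{t\ge t_0}\Big|\P\Big(\frac{\lambda_1(H)-E_+}{\ell}\le t\Big)-\TW_\beta(t)\Big|\le N^{-1/3+\epsilon}.
\end{equation}
For dependent coordinates, Bao and Xu \cite{BX} obtained the limit for unconditional log-concave samples, and Chen and Lyu \cite{CL} obtained it under concentration of quadratic forms. To our knowledge the rate \eqref{SX} was not known in either setting.

These universality proofs compare the matrix with a Gaussian or Gaussian-divisible one. For the central limit theorem there is an intrinsic alternative. Stein's method \cite{Stein,Tik} bounds the distance to the normal law linearly by the defect in Gaussian integration by parts; see \cite{LLW} for its use on Gaussian fluctuations of eigenvalues. We ask whether the Tracy--Widom laws admit such a method.

The natural substitutes for Gaussian integration by parts are the loop equations. We call
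\begin{equation}\label{particle}
s(z)=b+\sum_j\Big(\frac1{x_j-z}-\frac{x_j}{1+x_j^2}\Big),\qquad b,x_j\in\R,\quad \sum_j\frac1{1+x_j^2}<\infty,
\end{equation}
a \emph{particle function}. The particles $x_j$ may be finite or infinite in number, and may repeat. Throughout, $\kappa:=\beta/2$. Let $D_z$ be the derivation with $D_zs(w):=\partial_w\frac{s(z)-s(w)}{z-w}$. The loop equations for a random $s$ read
\begin{equation}\label{loop}
\E\Big[\big(s(z)^2+P(z)+(\kappa^{-1}-1)s'(z)\big)G+\kappa^{-1}D_zG\Big]=0,\qquad G=\prod_{j=1}^ns(w_j),
\end{equation}
for all $n\ge0$ and $z,w_j\in\C\setminus\R$. Here $P(z)=-z$ at the edge and $P(z)=1$ in the bulk. Bourgade and Huang \cite{BH} showed that the $\mathrm{Airy}_\beta$ and $\mathrm{Sine}_\beta$ processes solve these equations, and that they are the only solutions when $\beta$ is rational. They conjectured uniqueness for all $\beta>0$. Their convergence criterion gives no rate.

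\subsection{Main results and strategy}

Let $s$ have particles $x_1\ge x_2\ge\cdots$. For real $w>x_1$ and $\Re z>x_1$ define
\begin{equation}\label{defL}
F(w,z):=\exp\Big(\kappa\int_w^zs(v)\dd v\Big),\qquad
\cL(w,z):=\Big(s(z)^2-z+\frac{s'(z)}\kappa-\frac{s(z)-s(w)}{z-w}\Big)F(w,z).
\end{equation}
Set $F=\cL=0$ for $w\le x_1$. Thus $\cL$ is the integrand of the edge equation \eqref{loop} with $G=F$. Note that $|F(w,w+\ii y)|\le1$ for real $y$.

For an integer $L$, we call $s$ \emph{$L$-regular} if
\begin{equation}\label{regular}
x_1<L,\qquad x_L\ge-L,\qquad s(L)\ge1,\qquad s(3L)\le L.
\end{equation}
These are crude conditions: at a soft edge $x_j\approx-cj^{2/3}$, and $s(w)\approx\sqrt w$ for large $w$.

\begin{theorem}[Stein equation for the Tracy--Widom laws]\label{stein}
For every $\beta>0$ there are $c,C>0$ with the following property. For every integer $L\ge C$ and every $t\in[-L,L]$ there is a function $k:\R^2\to\C$, supported in $[-L,2L]\times[-L,L]$, such that every $L$-regular particle function with $x_1\ne t$ satisfies
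\begin{equation}\label{steineq}
\Big|\one(x_1\le t)-\TW_\beta(t)-\int_{x_1}^{2L}\!\!\int_\R k(w,y)\,\cL(w,w+\ii y)\dd y\dd w\Big|\le C\ee^{-cL}.
\end{equation}
The outer integral is improper at $x_1$. Moreover $|k|\le\beta/(2\pi)$, and for $0<a\le|y|$,
\begin{equation}\label{factors}
\int_\R|k(w,y)|\dd w\le CL^2|y|\log\Big(2+\frac1{|y|}\Big),\qquad
\int_\R|k(w+a,y)-k(w,y)|\dd w\le CL^4\sqrt{a|y|}.
\end{equation}
\end{theorem}

This is a deterministic statement, and $k$ is given explicitly in \eqref{defk}. Taking expectations gives the following inequality.

\begin{corollary}[Berry--Esseen inequality]\label{BE}
Let $L\ge C$, and let $s$ be a random particle function that is $L$-regular on an event $\Xi$. If $x_1$ has a bounded density, then
\[
\sup_{t\in\R}\big|\P(x_1\le t)-\TW_\beta(t)\big|\le\frac\beta{2\pi}\int_{-L}^{2L}\!\!\int_{-L}^{L}\big|\E[\one_\Xi\,\cL(w,w+\ii y)]\big|\dd y\dd w+\P(\Xi^c)+C\ee^{-cL}.
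\]
\end{corollary}

The size of the density does not enter the bound, and a bounded density can always be arranged by a small independent translation.

We turn to sample covariance matrices. Define the bilinear form $\cC_\mu$ on $\C^{M\times M}$ by
\begin{equation}\label{defC}
\E\big[(\xi_\mu^*A\xi_\mu-\Tr A)(\xi_\mu^*B\xi_\mu-\Tr B)\big]=\Tr AB+(2-\beta)\Tr AB^{\mathsf T}+\cC_\mu(A,B).
\end{equation}
It vanishes for Gaussian samples. Let $\|\cC_\mu\|$ be the Euclidean norm of its $M^4$ coefficients. With $\prec$ as defined below, we assume the following uniformly in $\mu$.
\begin{itemize}
\item[(A1)] For each fixed $p$ and all deterministic $A$, we have $\|\xi_\mu^*A\xi_\mu-\Tr A\|_{L^p}\prec\|A\|_\HS$.
\item[(A2)] $\|\cC_\mu\|\prec\sqrt N$.
\item[(A3)] The local Marchenko--Pastur law holds near $E_+$, in the form \eqref{LL}.
\end{itemize}

\begin{theorem}[Quantitative Tracy--Widom law for dependent coordinates]\label{cov}
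Under {\rm(A1)--(A3)}, for every $\epsilon>0$ and all large $N$,
\begin{equation}\label{rate}
\sup_{t\in\R}\Big|\P\Big(\frac{\lambda_1(H)-E_+}{\ell}\le t\Big)-\TW_\beta(t)\Big|\le N^{-1/3+\epsilon}.
\end{equation}
\end{theorem}

\begin{corollary}\label{logconcave}
The bound \eqref{rate} holds if the $\xi_\mu\in\R^M$ are i.i.d.\ with any centered isotropic log-concave law and $\gamma$ converges to a limit other than $1$.
\end{corollary}

The condition on $\gamma$ serves only to quote known local laws. Theorem \ref{cov} also contains \eqref{SX}, in both the real and the complex case. With the centering $E_+$ the exponent $1/3$ is sharp: by \cite{Ma} it is attained by real Gaussian samples.

Our last result proves the conjecture of \cite{BH}.

\begin{theorem}[Loop equations determine the local statistics]\label{unique}
Let $\beta>0$. Let $s$ be a random particle function, possibly with an added term $b'z$, $b'\ge0$. Suppose that $s(z)$ has finite moments of all orders for $z\notin\R$. Then each of the two hierarchies \eqref{loop} determines the law of $s$. Hence the particles form the $\mathrm{Airy}_\beta$ process if $P(z)=-z$, and the $\mathrm{Sine}_\beta$ process of intensity $1/\pi$ if $P(z)=1$.
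\end{theorem}

The last sentence uses that these two processes solve \eqref{loop}, which is proved in \cite[Section 3]{BH}.

The idea is to attach independent Gamma weights to the particles. This turns $s$ into a function $m$, and $F$ is the conditional characteristic function of $m(w)$. The hierarchy for $s$ does not close. But for the test function $F$ it becomes a Fokker--Planck equation for the law of the single real variable $m(w)$, with $w$ as time. This equation belongs to a Riccati diffusion that forgets its past exponentially fast, so It\^o's formula gives a bound that is both linear and local. For sample covariance matrices, removing one sample multiplies $F$ by an explicit scalar. The defect can therefore be computed by one Taylor expansion. For Theorem \ref{unique} we evaluate $m$ at several complex points, where the corresponding diffusion contracts the hyperbolic metric.

Several ingredients come from earlier work. The Riccati description of $\TW_\beta$ is due to Ram\'irez, Rider and Vir\'ag \cite{RRV}. The differential operator in \eqref{PDE} is the one Bloemendal and Vir\'ag \cite{BV} found for spiked ensembles; for its relation to quantum Painlev\'e equations see Rumanov \cite{Rum}. The Gamma weights are the spectral weights of the $\beta$-ensembles \cite{DE,NV}, and powers $-\beta/2$ of characteristic polynomials appear in formulas for spiked models \cite{For}. Bourgade and Huang linearize \eqref{loop} using ratios of characteristic polynomials with exponents $1$ and $-\beta/2$. Balancing these exponents requires rational $\beta$, whereas our exponents $\pm\beta/2$ always balance. The bulk diffusion \eqref{SDE} is a form of the one used by Valk\'o and Vir\'ag \cite{VV}. What is new here is that these diffusions govern an \emph{arbitrary} configuration, with the loop defect as the only source term.

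{\it Organization of the paper:} Section \ref{sec:prelim} collects preliminaries. Theorem \ref{stein} is proved in Section \ref{sec:stein}. In Section \ref{sec:cov} we deduce Theorem \ref{cov} from a bound on the defect, Proposition \ref{defect}, which is proved in Section \ref{sec:defect}. Section \ref{sec:unique} contains the proof of Theorem \ref{unique}.

{\it Notations:} The constants $c,C$ may depend on $\beta$ and on the constants in the assumptions. We write $X\lesssim Y$ for $X\le CY$. An event has \emph{overwhelming probability} if its complement has probability $O(N^{-D})$ for every $D$. As in \cite{EKY}, $X\prec Y$ or $X=O_\prec(Y)$ means that for each $\epsilon>0$ we have $|X|\le N^\epsilon Y$ with overwhelming probability, uniformly in all parameters. We use this for deterministic quantities too. The trace norm is denoted by $\|\cdot\|_1$.

\section{Preliminaries}\label{sec:prelim}

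\subsection{The Riccati diffusion}

Let $\sigma:=2/\sqrt\beta$, so that $\sigma^2/2=1/\kappa$. Let $B$ be a Brownian motion and let $p$ solve
\[
\mathrm dp_w=(w-p_w^2)\dd w+\sigma\dd B_w\quad(w>t),\qquad p_t=+\infty.
\]
Let $\tau$ be the time at which $p$ explodes to $-\infty$. By \cite{RRV} (see also \cite{BV}),
\begin{equation}\label{RRV}
\TW_\beta(t)=\P(\tau=\infty),\qquad \TW_\beta(-L)+1-\TW_\beta(L)\le C\ee^{-cL}.
\end{equation}

\begin{lemma}\label{riccati}
Let $L\ge C$, $|t|\le L$ and $K:=L+\sigma\sup_{t\le w\le3L}|B_w-B_t|$. Then
\begin{gather}
|p_w|\le5K+\frac4{\min(w-t,\tau-w)}\qquad\text{for } t<w<\min(\tau,2L),\label{pbound}\\
\P\big(\tau>2L\text{ and }p_w\le0\text{ for some }w\in[2L,\tau)\big)\le C\ee^{-cL}.\label{forget}
\end{gather}
\end{lemma}

\begin{proof}
The function $r_w:=p_w-\sigma(B_w-B_t)$ satisfies $r'=w-p^2$. Hence $r'\le-r^2/4$ whenever $|r|\ge4K$ and $w\le3L$. It follows that $r_w\le\max(4K,4/(w-t))$. It also follows that $\tau-w\le4/|r_w|$ if $r_w\le-4K$ and $w\le 2L$. This gives \eqref{pbound}.

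For $w\ge L$ put $Y:=p_w+\sqrt w$. By It\^o's formula, the bounded process $-(1+Y^2)^{-1/2}$ has drift
\[
(1+Y^2)^{-3/2}\Big(Y^2(2\sqrt w-Y)+\frac Y{2\sqrt w}+\frac{1-2Y^2}{\kappa(1+Y^2)}\Big).
\]
In the region $p\le\sqrt w/2$ we have $2\sqrt w-Y\ge(\sqrt w+|Y|)/5$. So for large $L$ the drift is at least some $c>0$ there. From any starting point, the expected time to explode or to leave the region is thus at most $1/c$. By the Markov property, outside an event of probability $C\ee^{-cL}$, either $\tau\le2L$ or $p_v\ge\sqrt v/2$ for some $v\in[L,2L]$.

Suppose that after such a $v$ the path reaches $0$, first at time $v_2$. Let $v_1\ge L$ be the last time before $v_2$ with $p_{v_1}=\sqrt{v_1}/2$. On $[v_1,v_2]$ the drift of $p$ is at least $3v_1/4$, so
\[
\sigma(B_{v_2}-B_{v_1})\le-\tfrac12\sqrt{v_1}-\tfrac34v_1(v_2-v_1).
\]
The probability that this happens with $v_1\in[n,n+1]$ is at most $C\ee^{-cn}$. Summing over $n\ge L$ proves \eqref{forget}.
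\end{proof}

\subsection{Random weights and regular particle functions}

Let $\omega_j$ be i.i.d.\ Gamma variables with shape $\kappa$ and mean $1$, independent of everything else. Define
\begin{equation}\label{defm}
m(z):=s(z)+\sum_j\frac{\omega_j-1}{x_j-z}.
\end{equation}
Almost surely the series converges locally uniformly away from the particles, and $\Im m(z)=\Im z\sum_j\omega_j|x_j-z|^{-2}$. Since $\E\,\ee^{a\omega_j}=(1-a/\kappa)^{-\kappa}$ for $\Re a<\kappa$, we have
\begin{equation}\label{charf}
\E_\omega\,\ee^{\kappa(z-w)m(w)}=F(w,z)\qquad(w>x_1,\ \Re z>x_1).
\end{equation}
Indeed, a term $1/(x_j-z)$ of $s$ contributes the factor $((w-x_j)/(z-x_j))^\kappa$ to both sides.

In Sections \ref{sec:prelim}--\ref{sec:defect} we write
\[
\delta:=w-x_1,\qquad \rho:=|z-x_1|,\qquad y:=\Im z.
\]

\begin{lemma}\label{regbounds}
Let $s$ be $L$-regular. For $\Re z\ge x_1$,
\begin{equation}\label{basic}
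\sum_j\frac1{(3L-x_j)^2}\le1,\qquad |z-x_j|\ge\frac{\rho}{\rho+4L}\,(3L-x_j).
\end{equation}
For $x_1<w\le2L$ and $w\le\Re z\le w+1$,
\begin{equation}\label{Lbound}
|\cL(w,z)|\lesssim\frac{(L+|y|)^4}{\delta\rho}|F(w,z)|,\qquad
|F(w,z)|\le\Big(\frac\delta\rho\Big)^\kappa\ee^{\kappa(L+1)(\Re z-w)}\Big(1+\frac{y^2}{16L^2}\Big)^{-\kappa(L-1)/2}.
\end{equation}
\end{lemma}

\begin{proof}
The function $s$ is concave on $(x_1,\infty)$, so $s'(3L)\le(s(3L)-s(L))/(2L)\le1$. The second bound in \eqref{basic} follows from $|z-x_j|\ge\max(\rho,x_1-x_j)$ and $3L-x_1\le4L$. These two bounds give
\[
|s(z)-s(3L)|\le\frac{(\rho+4L)^2}\rho,\qquad |s'(z)|\le\frac{(\rho+4L)^2}{\rho^2},\qquad \Big|\frac{s(z)-s(w)}{z-w}\Big|\le\frac{(\rho+4L)(\delta+4L)}{\rho\delta}.
\]
Since $\delta\le\rho$, the bound on $\cL$ follows.

Next, $F=(\delta/(z-x_1))^\kappa F_2$, where $F_2$ is built from $s_2(v):=s(v)+1/(v-x_1)$. We integrate $s_2$ first horizontally and then vertically. On $(x_1,3L]$ it is increasing, hence at most $L+1$. The vertical segment contributes a factor of modulus $\prod_{j\ge2}(1+y^2/(\Re z-x_j)^2)^{-\kappa/2}$. Finally, $\Re z-x_j\le4L$ for $j\le L$.
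\end{proof}

\subsection{Local Marchenko--Pastur laws}

Let $H^{(\mu)}:=H-\xi_\mu\xi_\mu^*/N$, with eigenvalues $\lambda_1^{(\mu)}\ge\dots\ge\lambda_M^{(\mu)}$, and let $R^{(\mu)}(\zeta):=(\zeta-H^{(\mu)})^{-1}$. Let $r_0(\zeta)$ be the solution of
\begin{equation}\label{MP}
\frac1{1-r_0}=1-\gamma+\zeta r_0
\end{equation}
that behaves like $\gamma/\zeta$ at infinity. It has a square root singularity at $E_+$, where it takes the value $r_*:=\sqrt\gamma/(1+\sqrt\gamma)$. Assumption (A3) means that there is $c_0>0$ such that
\begin{equation}\label{LL}
\begin{gathered}
\big|\langle e,R^{(\mu)}(\zeta)e'\rangle-\gamma^{-1}r_0(\zeta)\langle e,e'\rangle\big|\prec\sqrt{\frac{|\Im r_0(\zeta)|}{Nv}}+\frac1{Nv},\\
\Big|\frac1N\Tr R^{(\mu)}(\zeta)-r_0(\zeta)\Big|\prec\frac1{Nv},\qquad |\lambda_j^{(\mu)}-E_+|\prec\Big(\frac jN\Big)^{2/3}.
\end{gathered}
\end{equation}
These bounds are uniform in $\mu$, in $j$, in deterministic unit vectors $e,e'$, and in $\zeta=E+\ii v$ with $|E-E_+|\le c_0$ and $N^{-1+\epsilon}\le v\le c_0$, for each fixed $\epsilon>0$.

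For independent coordinates \eqref{LL} is proved in \cite{PY,BEKYY}. For log-concave samples the second line is due to Bao and Xu \cite{BX}. The first line is the local law of Ma and Misiakiewicz \cite{MM}, which holds under concentration of quadratic forms. Normalizing $H^{(\mu)}$ by $N$ rather than $N-1$ changes the estimates by less than the stated errors.

\section{Proof of Theorem \ref{stein}}\label{sec:stein}

\begin{proof}[Proof of Theorem \ref{stein}]
Define
\begin{equation}\label{defk}
k(w,y):=\frac\kappa{2\pi}\,\E\Big[\big(\ee^{\ii\kappa yp_w}-\ee^{-2\ii\kappa yL}\big)\one(\tau>w)\Big]\qquad(t<w<2L,\ |y|<L),
\end{equation}
and $k:=0$ elsewhere. Then $|k|\le\beta/(2\pi)$. Fix an $L$-regular $s$.

\emph{Step 1: a differential identity.} For $w>x_1$ let $\Phi(w,\theta):=\P_\omega(m(w)+\theta>0)$. Put $\lambda=\kappa(z-w)$ and $f(w,\lambda):=F(w,z)$. Differentiating \eqref{defL} gives
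\[
\partial_\lambda^2f=\big(s(z)^2+\kappa^{-1}s'(z)\big)f,\qquad \frac{\partial_wf}\lambda=\frac{s(z)-s(w)}{z-w}f.
\]
Therefore
\begin{equation}\label{Lf}
\cL=\Big(\partial_\lambda^2-w-\frac\lambda\kappa\Big)f-\frac{\partial_wf}\lambda.
\end{equation}
Take $\lambda=\ii\kappa y$. By \eqref{charf}, $f$ is then the characteristic function of $m(w)$. For large $L$, Lemma \ref{regbounds} shows that $f$ and the derivatives above are $O(|y|^{-10})$, locally uniformly in $w\in(x_1,2L]$. By Fourier inversion $\Phi$ is of class $C^{1,2}$, with
\[
\partial_\theta\Phi=\frac\kappa{2\pi}\int_\R\ee^{\lambda\theta}f\dd y,\qquad \partial_w\Phi=\frac\kappa{2\pi}\int_\R\ee^{\lambda\theta}\frac{\partial_wf}\lambda\dd y.
\]
Under this transform $\partial_\theta$ corresponds to $\lambda$, and $\theta^2$ corresponds to $\partial_\lambda^2$. So \eqref{Lf} becomes
\begin{equation}\label{PDE}
\Big(\partial_w+\frac1\kappa\partial_\theta^2+(w-\theta^2)\partial_\theta\Big)\Phi(w,\theta)=-\frac\kappa{2\pi}\int_\R\ee^{\ii\kappa y\theta}\cL(w,w+\ii y)\dd y.
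\end{equation}

\emph{Step 2: It\^o's formula.} The operator in \eqref{PDE} is the generator of $(w,p_w)$. Let $\max(t,x_1)<w_0<2L$. On $[w_0,2L]\times\R$ the right side of \eqref{PDE} is bounded, and $\Phi\to0$ uniformly as $\theta\to-\infty$. Hence
\begin{multline}\label{ito}
\E[\Phi(w_0,p_{w_0});\tau>w_0]-\E[\Phi(2L,p_{2L});\tau>2L]\\
=\frac\kappa{2\pi}\int_{w_0}^{2L}\!\!\int_\R\E[\ee^{\ii\kappa yp_w};\tau>w]\,\cL(w,w+\ii y)\dd y\dd w.
\end{multline}
Let $w_0\downarrow\max(t,x_1)$. If $x_1<t$, then $p_{w_0}\to+\infty$ and the first term tends to $1$. If $x_1>t$, then $m(w_0)\to-\infty$ while $p_{w_0}$ stays bounded above, and the first term tends to $0$.

For the second term, \eqref{charf} and $s\ge1$ on $[L,2L]$ give
\[
\P_\omega(m(2L)\le0)\le\E_\omega\ee^{-\kappa Lm(2L)}=F(2L,L)\le\ee^{-\kappa L}.
\]
Thus $\Phi(2L,\theta)\ge1-\ee^{-\kappa L}$ for $\theta\ge0$. By \eqref{RRV} and \eqref{forget}, the second term in \eqref{ito} equals $\TW_\beta(t)+O(\ee^{-cL})$.

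\emph{Step 3: passing to the kernel $k$.} The function $z\mapsto\ee^{-2\kappa L(z-w)}\cL(w,z)$ is analytic for $\Re z>x_1$. Move the line of integration from $\Re z=w$ to $\Re z=w+1$. Then \eqref{Lbound} gives
\[
\Big|\int_\R\ee^{-2\ii\kappa yL}\cL(w,w+\ii y)\dd y\Big|\le C\ee^{-cL}\delta^{\kappa-1}.
\]
By \eqref{Lbound} the same bound holds for $\int_{|y|\ge L}|\cL(w,w+\ii y)|\dd y$. Since $\delta^{\kappa-1}$ is integrable at $0$, replacing the kernel in \eqref{ito} by $k$ costs $O(\ee^{-cL})$. This proves \eqref{steineq}.

\emph{Step 4: the bounds \eqref{factors}.} Let $|y|<L$, and let $d(w)$ be the distance from $w$ to $\{t,\tau,2L\}$. By \eqref{pbound}, the random variable in \eqref{defk} is $O(\min\{1,|y|(K+1/d(w))\})$. Integrate in $w$ and use $\E K^2\lesssim L^2$ to get the first bound.

For the second bound, the points with $d(w)\le2a$ contribute $O(a)$. At the other points of $(t,\min(\tau,2L))$, \eqref{pbound} gives
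\[
|p_{w+a}-p_w|\lesssim|B_{w+a}-B_w|+aK^2+a\,d(w)^{-2}.
\]
Also $\int\min\{1,a|y|d(w)^{-2}\}\dd w\lesssim\sqrt{a|y|}$. The total is therefore
\[
O\big(a+L|y|\sqrt a+L^3a|y|+\sqrt{a|y|}\big)=O\big(L^4\sqrt{a|y|}\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{BE}]
If $x_1$ has density at most $\fD$, then \eqref{factors} gives, for every deterministic $g\ge0$,
\begin{equation}\label{principle}
\E\int_{x_1}^\infty|k(w,y)|\,g(w-x_1)\dd w\le C\fD L^2|y|\log\Big(2+\frac1{|y|}\Big)\int_0^\infty g(\delta)\dd\delta.
\end{equation}
We have $\int_0^\infty\delta^{\kappa-1}\rho^{-\kappa-1}\dd\delta\lesssim1/|y|$ when $\rho=|\delta+\ii y|$. So \eqref{Lbound} and \eqref{principle} yield, for $0<y_0\le L$,
\begin{equation}\label{strip}
\E\Big[\one_\Xi\iint_{|y|\le y_0}|k\cL|\dd y\dd w\Big]\le C\fD L^6y_0\log\Big(2+\frac1{y_0}\Big).
\end{equation}
We may therefore multiply \eqref{steineq} by $\one_\Xi$, take expectations, and apply Fubini's theorem. This proves the claim for $|t|\le L$. For $|t|>L$ use \eqref{RRV} and the fact that $|x_1|\le L$ on $\Xi$.
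\end{proof}

\section{Proof of Theorem \ref{cov}}\label{sec:cov}

Fix a small $\epsilon>0$ and set
\[
h:=\frac{\sqrt{E_+}}{N\ell}\asymp N^{-1/3},\qquad y_0:=N^\epsilon h,\qquad\eta:=N^{2\epsilon}h.
\]
Let $u$ be uniform on $[-\eta,\eta]$ and independent of the samples. We use the coordinate $z$ defined by $\zeta=E_++\ell(z-u)$. For each $\mu$ put
\[
s(z):=N\ell r_*-\ell\Tr R^{(\mu)}(\zeta),\qquad Q(z):=N\ell r_*-\ell\,\xi_\mu^*R^{(\mu)}(\zeta)\xi_\mu,\qquad Z:=Q-s.
\]
We usually omit the index $\mu$. The function $s$ is a particle function with particles $x_j=(\lambda_j^{(\mu)}-E_+)/\ell+u$. Let $P_j$ be the corresponding rank one eigenprojections of $H^{(\mu)}$, and let $a_j:=\xi_\mu^*P_j\xi_\mu$. Then
\[
Q(z)=N\ell r_*+\sum_j\frac{a_j}{x_j-z}.
\]
The functions $F$ and $\cL$ always refer to $s$. We write $s_+$, $F_+$ and $x_j^+$ for the same objects built from $H$.

Let $q:=\xi_\mu^*R^{(\mu)}(\zeta)\xi_\mu/N$. Then $\det(\zeta-H)/\det(\zeta-H^{(\mu)})=1-q=(1+hQ(z))/\sqrt{E_+}$. Moreover, $x_1^+<w$ if and only if $x_1<w$ and $1+hQ(w)>0$. Hence, for non-real $z$,
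\begin{equation}\label{rankone}
s_+=s-\frac{hQ'}{1+hQ},\qquad F_+(w,z)=F(w,z)\,\frac{(1+hQ(w))_+^\kappa}{(1+hQ(z))^\kappa}.
\end{equation}
Next, $\Tr H(\zeta-H)^{-1}=\sum_\mu q_\mu/(1-q_\mu)$. Equivalently,
\[
\frac1N\sum_\mu\frac1{1-q_\mu}=1-\gamma+\frac\zeta N\Tr(\zeta-H)^{-1}.
\]
The choice \eqref{scales} gives $\ell r_*=h^2\sqrt{E_+}$, so this exact identity reads
\begin{equation}\label{exact}
\frac1N\sum_\mu\frac1{1+hQ_\mu(z)}=1-hs_+(z)+h^2(z-u)\Big(1-\frac{hs_+(z)}{\sqrt\gamma}\Big).
\end{equation}

\begin{lemma}\label{apriori}
There is an integer $L$ with $(\log N)^2\le L\prec1$ such that the event $\Xi_\mu:=\{s\text{ is $L$-regular}\}$ has overwhelming probability. Simultaneously for all $z$ with $\Re z\ge x_1$ and $|z|\le5L$,
\begin{equation}\label{Qbounds}
|s(z)|+|Q(z)|\prec\rho^{-1},\qquad|s'(z)|+|Q'(z)|\prec\rho^{-2}.
\end{equation}
If the term $j=1$ is removed from $s$ and $Q$, the same bounds hold with $|z-x_2|$ in place of $\rho$. Finally, $0\le x_1^+-x_1\prec h$.
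\end{lemma}

\begin{proof}
First let $L=\lceil N^a\rceil$ with a small fixed $a>0$. All claims in this paragraph hold with overwhelming probability. By \eqref{LL}, $|x_j|\prec j^{2/3}$, so $x_1\le L/2$ and $x_L\ge-L$. By \eqref{MP}, the function $s_0:=N\ell(r_*-r_0)$ satisfies \eqref{exact} with $Q_\mu=s_+=s_0$. Hence $s_0(z)=(1+o(1))\sqrt z$ for $|z|\asymp L$. Let $v\in\{L,3L\}$ and $z=v+\ii L/10$. Then \eqref{LL} gives $s(z)=(1+o(1))\sqrt z$, and $x_1\le L/2$ gives $|s(v)-s(z)|\le2\Im s(z)$. Thus $\sqrt v/2\le s(v)\le2\sqrt v$, and $s$ is $L$-regular. A diagonal argument allows $a=a_N\to0$ slowly.

By (A1) and \eqref{basic}, $\max_ja_j\prec1$ and $|Z(3L)|\prec1$. The bounds \eqref{Qbounds} and their variant now follow from \eqref{basic}, as in the proof of Lemma \ref{regbounds}. They show that $1+hQ(x_1+N^{a}h)>0$ with overwhelming probability, for every small fixed $a>0$. This gives the last claim.
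\end{proof}

Let $k$ be the kernel of Theorem \ref{stein} for this $L$ and for $|t|\le L$.

\begin{proposition}[Size of the defect]\label{defect}
Let $\fD\ge1$ bound the density of $x_1$ for every $\mu$. Then, uniformly in $t$,
\[
\Big|\frac1N\sum_\mu\E\Big[\one_{\Xi_\mu}\iint k(w,y)\,\cL_\mu(w,w+\ii y)\dd y\dd w\Big]\Big|\prec\eta+\fD y_0.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{cov}]
Let $\hat x:=(\lambda_1(H)-E_+)/\ell$, and let $D$ be the left side of \eqref{rate}. By Lemma \ref{apriori}, $|x_1-u-\hat x|\le\eta$ with overwhelming probability. The laws $\TW_1$ and $\TW_2$ have bounded densities. So the density of $x_1$ is at most
\[
\frac1{2\eta}\Big(\sup_a\P(|\hat x-a|\le2\eta)+N^{-1}\Big)\le C\Big(1+\frac D\eta\Big)=:\fD.
\]
Theorem \ref{stein} and Proposition \ref{defect} give, for $|t|\le L$,
\[
\Big|\frac1N\sum_\mu\P(x_{1,\mu}\le t)-\TW_\beta(t)\Big|\prec\eta+\fD y_0.
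\]
For $|t|>L$ this follows from \eqref{RRV}. Replacing $x_1$ by $\hat x$ costs a further $O(\eta)$. Hence $D\prec\eta+N^{-\epsilon}D$, and so $D\prec\eta\asymp N^{-1/3+2\epsilon}$. Since $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{logconcave}]
Assumption (A3) was discussed after \eqref{LL}. By Klartag's theorem \cite{Kl}, $\Var g(\xi)\le C_P\E|\nabla g(\xi)|^2$ with $C_P\lesssim\log M$. This inequality implies its $L^p$ versions, and applying them to $\xi^{\mathsf T}A\xi$ and $|A\xi|$ gives (A1).

The coefficients $\cC_{ijkl}$ are the fourth cumulants of $\xi$. For a real symmetric tensor $T$ let
\[
g(\xi):=\sum_{j,k,l}T_{jkl}\xi_j\xi_k\xi_l-3\sum_{j,k}T_{jkk}\xi_j,
\]
where $\xi_j$ now denotes a coordinate. Then $\E[\xi_ig]=\sum_{j,k,l}\cC_{ijkl}T_{jkl}$. Also $\partial_jg=3(\xi^{\mathsf T}T_j\xi-\Tr T_j)$, where $T_j:=(T_{jkl})_{k,l}$. Bessel's inequality and two applications of the Poincar\'e inequality give
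\[
\sum_i\E[\xi_ig]^2\le\Var g\le36C_P^2\|T\|^2.
\]
So $\cC$, viewed as an $M\times M^3$ matrix, has operator norm at most $6C_P$. Hence $\|\cC\|\le6C_P\sqrt M$, which is (A2).
\end{proof}

In the setting of \cite{SX}, (A1) is the standard moment bound for quadratic forms. There $\cC(A,B)=\sum_ic_iA_{ii}B_{ii}$ with bounded $c_i$, so (A2) holds as well. Thus \eqref{SX} is a special case of Theorem \ref{cov}.

\section{Proof of Proposition \ref{defect}}\label{sec:defect}

We work on $\Xi=\Xi_\mu$, which does not depend on $\xi_\mu$. Write $\E_\mu$ for the expectation over $\xi_\mu$, and put
\[
G(z):=\ell R^{(\mu)}(\zeta)=\sum_j\frac{P_j}{z-x_j}.
\]

\subsection{The cumulant term}

\begin{lemma}\label{cumulant}
Simultaneously for all $z,z'$ as in \eqref{Qbounds}, we have $|\cC(G(z),G(z'))|\prec h/(|z-x_1||z'-x_1|)$.
\end{lemma}

\begin{proof}
Consider a random matrix $A$ with $\|A\|\le N^C$. We say that it has \emph{size} $\alpha$ if $\|A\|_1\prec\alpha_1$ and $|\langle e,Ae'\rangle|\prec\alpha_2$ for deterministic unit vectors, with $\alpha_1\alpha_2\le\alpha^2$. An independent copy $\tilde A$ then satisfies $|\Tr A^*\tilde A|\prec\alpha^2$, by the singular value decomposition of $\tilde A$.

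Let $(\tilde A,\tilde B)$ be an independent copy of $(A,B)$. The number $\E|\cC(A,B)|^{2p}$ is the pairing of $(\cC\otimes\bar\cC)^{\otimes p}$ with $\E(A\otimes B\otimes\bar A\otimes\bar B)^{\otimes p}$. So the Cauchy--Schwarz inequality gives
\[
\E|\cC(A,B)|^{2p}\le\|\cC\|^{2p}\big(\E\big|\Tr A^*\tilde A\,\Tr B^*\tilde B\big|^{2p}\big)^{1/2}.
\]
By (A2), matrices of sizes $\alpha$ and $\alpha'$ therefore satisfy
\begin{equation}\label{replica}
|\cC(A,B)|\prec\sqrt N\,\alpha\alpha'.
\end{equation}

We now decompose $G(z)$. By \eqref{basic}, $G(z)=G(u+\ii)+\sum_jb_jP_j$, where $|b_j|\prec\rho^{-1}(1+|x_j|)^{-2}$ and $\sum_j|b_j|\prec\rho^{-1}$. The terms with $\lambda_j^{(\mu)}<E_+-c_0/2$ have total Hilbert--Schmidt norm $O_\prec(\rho^{-1}N^{-5/6})$. They are negligible, because $\|G(z)\|_\HS\prec\rho^{-1}$ and, by (A1),
\begin{equation}\label{Cop}
|\cC(A,B)|\prec\|A\|_\HS\|B\|_\HS.
\end{equation}
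For the other terms, \eqref{LL} gives $\langle e,P_je\rangle\prec1/N$. So these $P_j$ have size $N^{-1/2}$.

Let $R^\circ:=R^{(\mu)}-\gamma^{-1}r_0I$. Then
\[
G(u+\ii)=\frac\ell\gamma\,r_0(E_++\ii\ell)\,I+\ell R^\circ\Big(E_++\frac{\ii c_0}2\Big)-\ii\ell\int_\ell^{c_0/2}(R^\circ)'(E_++\ii v)\dd v.
\]
By \eqref{LL} and Cauchy's estimate, $(R^\circ)'(E_++\ii v)$ has $\alpha_1=Nv^{-1/2}$ and $\alpha_2=N^{-1/2}v^{-5/4}$. Its size is thus $N^{1/4}v^{-7/8}$, which is integrable at $0$. Similarly, $R^\circ(E_++\ii c_0/2)$ has size $N^{1/4}$.

So $G(z)$ is, up to the negligible part, the sum of $O(\ell)I$ and of pieces whose sizes add up to $O_\prec(\rho^{-1}N^{-5/12})$. By \eqref{replica}, pairs of such pieces contribute the factor $\sqrt N\,N^{-5/6}\asymp h$.

It remains to treat the identity matrix. By \eqref{Cop}, $\cC(I,A)=\Tr JA$ for a deterministic $J$ with $\|J\|_1\le\sqrt M\|J\|_\HS\prec N$. The same holds for $\cC(A,I)$. Hence $|\cC(\ell I,A)|+|\cC(A,\ell I)|\prec\ell N\alpha_2$. The values of $\alpha_2$ for all the pieces, including $\ell I$, add up to $O_\prec(\ell/\rho)$. Since $\ell^2N\asymp h$, the lemma follows.
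\end{proof}

\subsection{Expansion of the exact identity}

By \eqref{strip}, the region $|y|<y_0$ contributes $O_\prec(\fD y_0)$ in Proposition \ref{defect}. From now on $z=w+\ii y$ with $y_0\le|y|\le L$. Then $|hQ(z)|\prec h/\rho\le N^{-\epsilon}$. Functions written without an argument are evaluated at $z$. Define
\[
T_\mu:=\Big[-\frac Zh+\frac{Q^2-Q'}{1+hQ}-(z-u)\Big(1-\frac{hs_+}{\sqrt\gamma}\Big)\Big]F_+(w,z).
\]
By \eqref{rankone} and \eqref{exact},
\begin{equation}\label{sumT}
\sum_\mu T_\mu=0.
\end{equation}

Let $\varphi(v):=(1+v)_+^\kappa-1-\kappa v$ for real $v$. Since $\kappa\in\{1/2,1\}$, we have $|\varphi(v)|\lesssim\min(v^2,|v|)$. Also $Q(w)\le Q(3L)\prec1$. With \eqref{Qbounds} this gives
\begin{equation}\label{phibound}
(1+hQ(w))_+^\kappa\prec1,\qquad\big|(1+hQ(w))_+^\kappa-1\big|\prec\frac h\delta,\qquad|\varphi(hQ(w))|\prec\frac{h^2}{\delta(\delta+h)}.
\end{equation}
Insert \eqref{rankone} into $T_\mu$ and expand in $hQ(z)$. We obtain
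\begin{align}
T_\mu&=\Big[-\frac Zh+\kappa ZQ+Q^2-Q'-z+O_\prec\Big(\frac h{\rho^3}+\eta\Big)\Big](1+hQ(w))_+^\kappa F\nonumber\\
&=\tilde\cL-\frac1hZF\varphi(hQ(w))+O_\prec\Big(\frac{h|F|}{\delta\rho^2}+\eta\Big),\label{expansion}
\end{align}
where
\[
\tilde\cL:=\Big[-\frac Zh+\kappa Z\,(Q-Q(w))+Q^2-Q'-z\Big]F.
\]
The exceptional events do not affect the expectations below. Indeed, $1/(1-q)=1+\xi_\mu^*(\zeta-H)^{-1}\xi_\mu/N$, so $|T_\mu|\le N^C(1+|\xi_\mu|)^C$. On $\Xi$ the integral of $|k\tilde\cL|$ over $|y|\ge y_0$ obeys the same bound.

We have $\E_\mu Q=s$, and by \eqref{defC},
\[
\E_\mu[Z(z)Z(z')]=\frac1\kappa\,\frac{s(z)-s(z')}{z-z'}+\cC(G(z),G(z')).
\]
Since $F$ does not depend on $\xi_\mu$, it follows that
\[
\E_\mu\tilde\cL=\cL+\big[(1+\kappa)\,\cC(G(z),G(z))-\kappa\,\cC(G(z),G(w))\big]F.
\]
By Lemma \ref{cumulant}, the last term is absorbed by the error in \eqref{expansion}.

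Now $|F|\le(\delta/\rho)^\kappa$ and $\int_0^\infty\delta^{\kappa-1}\rho^{-\kappa-2}\dd\delta\lesssim y^{-2}$. By \eqref{principle}, the expected integral of this error against $|k|$ is therefore
\[
O_\prec\Big(\eta+\fD h\int_{y_0}^L\frac{\mathrm dy}y\Big)=O_\prec(\eta+\fD h).
\]
In view of \eqref{sumT}, Proposition \ref{defect} follows by integrating the next lemma over $y_0\le|y|\le L$.

\subsection{The singular term}

\begin{lemma}\label{singular}
For $y_0\le|y|\le L$,
\[
\E\Big[\one_\Xi\Big|\frac1h\int_{x_1}^\infty k(w,y)\,ZF\,\varphi(hQ(w))\dd w\Big|\Big]\prec\frac{\fD h}{|y|}.
\]
\end{lemma}

\begin{proof}
By \eqref{principle}, we may discard any term bounded by $|k|\,g(\delta)$ with $g$ deterministic and $\int g\prec h/y^2$. By \eqref{phibound}, the whole integrand has such a bound with
\[
g(\delta)=\frac{h\,(\delta/\rho)^\kappa}{\rho\,\delta\,(\delta+h)}.
\]
This settles the range $\delta\ge|y|$, and the whole range when $\kappa=1$. For $\kappa=1/2$ and $0<\delta<|y|$ we need a cancellation.

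Let $s_2$ and $Q_2$ denote $s$ and $Q$ without the term $j=1$. Write
\[
Q(w)=-\frac{a_1}\delta+Q_2(w),\qquad ZF=\delta^{1/2}U(\delta),\qquad U(\delta):=\frac{Z(z)}{(z-x_1)^{1/2}}\exp\Big(\frac12\int_w^zs_2\Big).
\]
Put $\Delta:=\min(x_1-x_2,|y|)$. The exponential has modulus at most $((\delta+\Delta)/|y|)^{1/2}$. So Lemma \ref{apriori} gives
\begin{equation}\label{Ubounds}
|Q_2(w)|\prec\frac1{\delta+\Delta},\qquad|U(\delta)|\prec\frac{(\delta+\Delta)^{1/2}}{y^2},\qquad|U'(\delta)|\prec\frac{(\delta+\Delta)^{-1/2}}{y^2}.
\end{equation}

First we replace $\varphi(hQ(w))$ by $\varphi(-ha_1/\delta)$. For all real $v,v'$ we have $|\varphi(v+v')-\varphi(v)|\le|v'|^{1/2}+|v'|$. If $|v|+|v'|\le1/2$, the difference is $O((|v|+|v'|)|v'|)$. Use the first bound for $\delta\le N^ah$ and the second for larger $\delta$, with $a>0$ arbitrarily small. This gives
\[
\delta^{1/2}(\delta+\Delta)^{1/2}\big|\varphi(hQ(w))-\varphi(-ha_1/\delta)\big|\prec\frac{h^2}{\delta+h}.
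\]
So the error has $g(\delta)=h/(y^2(\delta+h))$ on $(0,|y|)$, and may be discarded.

Next we replace $k(x_1+\delta,y)U(\delta)$ by $k(x_1,y)U(0)$. By \eqref{Ubounds}, the difference is dominated by
\[
|y|^{-3/2}\,|k(x_1+\delta,y)-k(x_1,y)|+\delta^{1/2}y^{-2}\,|k(x_1,y)|.
\]
By the two bounds in \eqref{factors}, this has expectation $O_\prec(\fD\delta^{1/2}/|y|)$. The cost of the replacement is thus
\[
O_\prec\Big(\frac{\fD}{|y|}\int_0^{|y|}\frac{h\dd\delta}{\delta+h}\Big)=O_\prec\Big(\frac{\fD h}{|y|}\Big).
\]

Finally, let $\alpha:=ha_1$. With overwhelming probability $\alpha\le|y|$, and then
\[
\int_0^{|y|}\delta^{1/2}\varphi(-\alpha/\delta)\dd\delta=\tfrac23\big((|y|-\alpha)^{3/2}-|y|^{3/2}\big)+\alpha|y|^{1/2}=O\big(\alpha^2|y|^{-1/2}\big).
\]
Since $|U(0)|\prec|y|^{-3/2}$ and $\E|k(x_1,y)|\prec\fD|y|$, the remaining term is also $O_\prec(\fD h/|y|)$.
\end{proof}

\section{Uniqueness for the loop equations: Proof of Theorem \ref{unique}}\label{sec:unique}

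Let $s$ be as in Theorem \ref{unique} and satisfy \eqref{loop}. Let $m$ be given by \eqref{defm}.

\subsection{Moment bounds and translation invariance}

We begin with the moment argument of Bourgade, Mody and Pain \cite{BMP}. Let $v:=\Im z>0$, $A:=s(z)^2+P(z)$ and $X:=\|A\|_{L^{2q}}$. Apply \eqref{loop} to $G=A^{q-1}\bar A^q$. We have $|s'(z)|\le|s(z)|/v$, and $|D_zs(w)|\le|s(z)|/v^2$ for $w\in\{z,\bar z\}$. So H\"older's inequality gives
\[
X^2\lesssim\frac{X(X+|P(z)|)^{1/2}}v+\frac{q(X+|P(z)|)}{v^2}.
\]
Consequently,
\begin{equation}\label{moments}
\|A\|_{L^{2q}}\lesssim\frac{\sqrt{q|P(z)|}}v+\frac q{v^2},\qquad\|s(z)\|_{L^{2q}}\lesssim\sqrt{|P(z)|}+\frac{\sqrt q}v.
\end{equation}
Let $z=\ii v\to\infty$. The second bound shows that $b'=0$ almost surely. The first shows that $s$ is almost surely not a real constant, so there is at least one particle. Since $s(z)$ is sub-Gaussian, \eqref{loop} extends by power series to exponentials of integrals of $s$ along compact paths in $\C\setminus\R$. By Cauchy's formula it also extends to polynomials in $s$ and its derivatives.

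\begin{lemma}\label{translation}
In the bulk case, the laws of $s$ and $m$ are invariant under real translations.
\end{lemma}

\begin{proof}
The argument is of Mermin--Wagner type. Let $W(z):=s(z)^2+1+(\kappa^{-1}-1)s'(z)$ and $Y_v:=\ii vW(\ii v)$. By \eqref{moments}, $(Y_v)_{v\ge1}$ is bounded in $L^2$. Let $Y$ be a weak limit point as $v\to\infty$. We have $\ii vD_{\ii v}s(w)\to-s'(w)$ in every $L^q$, locally uniformly in $w$. So \eqref{loop} gives
\[
\E[YG]=\kappa^{-1}\E[\partial G]
\]
for every polynomial $G$ in $s$ and its derivatives, where $\partial$ is the derivation with $\partial s=s'$.

Take $G=\bar Y_v$. The right side vanishes, because $\E W\equiv0$. So $Y$ is orthogonal to every $Y_v$, and hence $Y=0$. Thus $\E[\partial G]=0$ for all $G$, and the moments of $s$ are translation invariant. By \eqref{moments} they determine the law.
\end{proof}

\subsection{A Fokker--Planck equation}

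Let $w_1,\dots,w_n\in\C\setminus\R$ be distinct, and let $\lambda_1,\dots,\lambda_n\in\C$. Write $m_a:=m(w_a)$ and $m_a':=m'(w_a)$, and put
\[
\Lambda:=\sum_a\lambda_a,\qquad V:=\sum_a\lambda_am_a.
\]

\begin{proposition}\label{FP}
For all sufficiently small $\lambda$, in the edge and bulk cases respectively,
\begin{align}
-\E\Big[\sum_a\lambda_am_a'\,\ee^V\Big]&=\E\Big[\Big(\sum_a\lambda_a(w_a-m_a^2)+\frac{\Lambda^2}\kappa\Big)\ee^V\Big],\label{FPedge}\\
\E\Big[\sum_a\lambda_aw_am_a'\,\ee^V\Big]&=\E\Big[\Big(\sum_a\lambda_aw_a(1+m_a^2)+\frac{V^2+\Lambda^2}\kappa\Big)\ee^V\Big].\label{FPbulk}
\end{align}
Moreover, the law of $m$ determines the law of $s$.
\end{proposition}

\begin{proof}
By continuity we may assume that every $\lambda_a\ne0$. Define $\psi$, $\Pi$, $z_a$ and $c_a$ by
\[
\psi(x):=\sum_a\frac{\lambda_a}{x-w_a},\qquad\Pi(x):=1-\frac{\psi(x)}\kappa=\prod_a\frac{x-z_a}{x-w_a},\qquad\frac1{\Pi(x)}=1+\frac1\kappa\sum_a\frac{c_a}{x-z_a}.
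\]
Then $z_a=w_a+\lambda_a/\kappa+O(|\lambda|^2)$. Expanding at infinity gives
\begin{equation}\label{sumrules}
\kappa\sum_a(z_a-w_a)=\sum_ac_a=\Lambda,\qquad\sum_ac_az_a=\sum_a\lambda_aw_a+\frac{\Lambda^2}\kappa.
\end{equation}
As in \eqref{charf},
\[
\E_\omega\ee^V=\exp\Big(\kappa\sum_a\int_{w_a}^{z_a}s\Big)=:G.
\]
Differentiating $\E G$ once in each $z_a$ at $z_a=w_a$ recovers the moments of $s$. This proves the last claim.

For this $G$, equation \eqref{loop} reads $\E[\mathcal B(z)G]=0$, where
\[
\mathcal B(z):=s(z)^2+P(z)+\sum_j\Big(\frac{\kappa^{-1}-1}{(x_j-z)^2}+\frac1{x_j-z}\,\frac{\Pi'(x_j)}{\Pi(x_j)}\Big).
\]
Write $\langle X\rangle:=\E_\omega[X\ee^V]/G$. We claim that for $\nu\in\{0,1\}$ and every configuration,
\begin{equation}\label{algebra}
\sum_a\lambda_aw_a^\nu\langle m_a^2-m_a'\rangle=\sum_ac_az_a^\nu\big(\mathcal B(z_a)-P(z_a)\big)+\frac\nu\kappa\Big(\Lambda\sum_a\lambda_a\langle m_a'\rangle-\langle V^2\rangle\Big).
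\end{equation}
Granting this, multiply by $G$, take expectations, and use \eqref{sumrules}. With $\nu=0$ and $P(z)=-z$ we get \eqref{FPedge}. With $\nu=1$ and $P=1$ we get \eqref{FPbulk}, because $\E[\sum_a\lambda_am_a'\ee^V]=0$ by Lemma \ref{translation}.

It remains to prove \eqref{algebra}. Under $\langle\cdot\rangle$ the $\omega_j$ factorize, with means $1/\Pi(x_j)$ and variances $1/(\kappa\Pi(x_j)^2)$. Hence
\[
\langle m(z)\rangle=s(z)+\frac1\kappa\sum_ac_a\frac{s(z)-s(z_a)}{z-z_a}=\frac{s(z)}{\Pi(z)}-S(z),\qquad S(z):=\frac1\kappa\sum_a\frac{c_as(z_a)}{z-z_a}.
\]
The residue of $-\kappa\Pi$ at $w_a$ is $\lambda_a$. Integrate $-\kappa\Pi\langle m\rangle$ and
\[
-\kappa z^\nu\Pi\langle m\rangle^2=-\kappa z^\nu\big(s^2/\Pi-2sS+\Pi S^2\big)
\]
over small circles around the pairs $(w_a,z_a)$. The rational terms $\Pi S$ and $z^\nu\Pi S^2$ are evaluated at infinity. We find $\langle V\rangle=\sum_ac_as(z_a)$ and
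\begin{equation}\label{quadratic}
\sum_a\lambda_aw_a^\nu\langle m_a\rangle^2=\sum_ac_az_a^\nu s(z_a)^2-\frac\nu\kappa\langle V\rangle^2.
\end{equation}

After subtracting \eqref{quadratic}, both sides of \eqref{algebra} are sums over the particles. Put
\[
g(x):=\sum_a\frac{c_az_a^\nu}{x-z_a}=\frac{x^\nu\psi(x)}{\Pi(x)}-\nu\Lambda.
\]
A particle at $x$ contributes equally to the two sides precisely when
\[
\Big(\frac1\Pi-\frac1{\kappa\Pi^2}\Big)(x^\nu\psi)'=\Big(1-\frac1\kappa\Big)g'+g\frac{\Pi'}\Pi+\nu\Big(\Lambda\frac{\Pi'}\Pi-\frac{\psi^2}{\kappa^2\Pi^2}\Big).
\]
Recall that $\psi=\kappa(1-\Pi)$. For $\nu=0$, both sides equal $\Pi'/\Pi^2-\kappa\Pi'/\Pi$. For $\nu=1$, both equal $x$ times this expression, plus $\psi/\Pi-\psi/(\kappa\Pi^2)$.
\end{proof}

\subsection{Hyperbolic contraction}

\begin{proof}[Proof of Theorem \ref{unique}]
Fix distinct $w_1,\dots,w_n$ in the upper half-plane. For $t\le0$ put $w_a(t):=w_a-t$ at the edge and $w_a(t):=\ee^tw_a$ in the bulk. Let $\pi_t$ be the law of $(m(w_a(t)))_a$.

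Apply Proposition \ref{FP} to the points $w_a(t)$ together with their conjugates. Both sides are analytic in a tube around the set of $\lambda$ for which $V$ is purely imaginary. So the identities hold for all characters of $\C^n$. By Fourier inversion, $(\pi_t)$ is a weak solution of the Fokker--Planck equation of
\begin{equation}\label{SDE}
\begin{aligned}
\mathrm dX_a&=(w_a(t)-X_a^2)\dd t+\sigma\dd B_1&&\text{(edge)},\\
\mathrm dX_a&=w_a(t)(1+X_a^2)\dd t+\sigma(X_a\dd B_1+\mathrm dB_2)&&\text{(bulk)}.
\end{aligned}
\end{equation}
Here $B_1,B_2$ are independent real Brownian motions, common to all $a$. The coefficients are locally Lipschitz, and integrable against $\pi_t\dd t$ on bounded time intervals. The superposition principle \cite[Theorem 2.5]{Tre} therefore provides a solution on $[-T,0]$ with marginals $\pi_t$. By pathwise uniqueness, every solution started with law $\pi_{-T}$ has these marginals. The solutions stay in the upper half-plane.

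Let $\hat s$ be a second solution of the same hierarchy, with weighted function $\hat m$. Couple $m$ and $\hat m$ as specified below. Start $X$ and $\hat X$ at time $-T$ from $(m(w_a(-T)))_a$ and $(\hat m(w_a(-T)))_a$, and drive them by the same independent noise. Fix $a$, drop it from the notation, and let
\[
\varrho_t:=\frac{|X-\hat X|^2}{\Im X\,\Im\hat X}.
\]
The noise acts by real affine maps, which preserve $\varrho$. A drift $\alpha+\alpha'X^2$ changes $\log\varrho$ at the rate
\[
-\frac{\Im\alpha+|X|^2\Im\alpha'}{\Im X}-\frac{\Im\alpha+|\hat X|^2\Im\alpha'}{\Im\hat X}.
\]
In both cases $\alpha=w(t)$ and $\Im\alpha'\ge0$. Hence
\begin{equation}\label{contract}
\varrho_0\le\varrho_{-T}\,\ee^{-I_T},\qquad I_T:=\int_{-T}^0\frac{\Im w(t)}{\Im X(t)}\dd t.
\end{equation}

\emph{The edge.} Take any coupling. The functions $m$ and $\hat m$ map the upper half-plane into itself. So the Schwarz--Pick lemma gives $\varrho_{-T}\le KT^C$ for $T\ge 1$, with $K$ a finite random variable independent of $T$. By \eqref{moments}, $\E\Im X(t)=\E\Im s(w-t)\lesssim(1+|t|)^{1/2}$. By the Cauchy--Schwarz inequality,
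\[
I_T\ge\frac{T^2\Im w}{\int_{-T}^0\Im X(t)\dd t}.
\]
Thus $I_T\ge T^{1/3}$ with probability tending to one.

\emph{The bulk.} By Lemma \ref{translation}, there is almost surely no particle at $0$. So $m$ is analytic near $0$, with $m(0)$ real and $m'(0)>0$. Integrate the one-point Fokker--Planck equation over $[-T-1,-T]$ and let $T\to\infty$. This gives
\[
\E\big[(1+m(0)^2)f''(m(0))\big]=0\qquad\text{for all }f\in C_c^\infty(\R).
\]
A nonnegative measure on $\R$ with zero second derivative is a multiple of Lebesgue measure. Hence $m(0)$ has the standard Cauchy law, and we may couple so that $m(0)=\hat m(0)$. Then $\varrho_{-T}$ has a finite limit as $T\to\infty$.

The continuous function $t\mapsto\Im m(w(t))/\Im w(t)$ tends to $m'(0)$ as $t\to-\infty$. So the variables $\Im X(t)/\Im w(t)$ are tight, uniformly in $t$ and $T$. Apply Markov's inequality to the fraction of time during which they are large. It shows that $I_T\to\infty$ in probability.

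In both cases \eqref{contract} gives $\varrho_0\to0$ in probability as $T\to\infty$, for every $a$. The laws of $X(0)$ and $\hat X(0)$ do not depend on $T$, so they coincide. Thus $m$ and $\hat m$ have the same law. By Proposition \ref{FP}, so do $s$ and $\hat s$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BX} Bao, Z., Xu, X.: \emph{Extreme eigenvalues of log-concave ensemble}, arXiv:2212.11634 (2022).

\bibitem{BEKYY} Bloemendal, A., Erd\H{o}s, L., Knowles, A., Yau, H.-T., Yin, J.: \emph{Isotropic local laws for sample covariance and generalized Wigner matrices}, Electron. J. Probab. {\bf 19}(33) (2014).

\bibitem{BV} Bloemendal, A., Vir\'ag, B.: \emph{Limits of spiked random matrices I}, Probab. Theory Relat. Fields {\bf 156}, 795--825 (2013).

\bibitem{BH} Bourgade, P., Huang, J.: \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617 (2026).

\bibitem{BMP} Bourgade, P., Mody, K., Pain, M.: \emph{Optimal local law and central limit theorem for $\beta$-ensembles}, Commun. Math. Phys. {\bf 390}, 1017--1079 (2022).

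\bibitem{CL} Chen, G., Lyu, X.: \emph{Tracy--Widom law for sample covariance matrices under quadratic form concentration}, arXiv:2610.41416 (2026).

\bibitem{DE} Dumitriu, I., Edelman, A.: \emph{Matrix models for beta ensembles}, J. Math. Phys. {\bf 43}, 5830--5847 (2002).

\bibitem{EK} El Karoui, N.: \emph{A rate of convergence result for the largest eigenvalue of complex white Wishart matrices}, Ann. Probab. {\bf 34}, 2077--2117 (2006).

\bibitem{EKY} Erd\H{o}s, L., Knowles, A., Yau, H.-T.: \emph{Averaging fluctuations in resolvents of random band matrices}, Ann. Henri Poincar\'e {\bf 14}, 1837--1926 (2013).

\bibitem{For} Forrester, P. J.: \emph{Probability densities and distributions for spiked and general variance Wishart $\beta$-ensembles}, Random Matrices Theory Appl. {\bf 2}, 1350011 (2013).

\bibitem{Joh} Johansson, K.: \emph{Shape fluctuations and random matrices}, Commun. Math. Phys. {\bf 209}, 437--476 (2000).

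\bibitem{Johnstone} Johnstone, I. M.: \emph{On the distribution of the largest eigenvalue in principal components analysis}, Ann. Stat. {\bf 29}, 295--327 (2001).

\bibitem{Kl} Klartag, B.: \emph{Logarithmic bounds for isoperimetry and slices of convex sets}, Ars Inven. Anal., Paper No. 4 (2023).

\bibitem{LLW} Lambert, G., Ledoux, M., Webb, C.: \emph{Quantitative normal approximation of linear statistics of $\beta$-ensembles}, Ann. Probab. {\bf 47}, 2619--2685 (2019).

\bibitem{MM} Ma, R., Misiakiewicz, T.: \emph{The anisotropic local law for sample covariance matrices under quadratic-form concentration}, arXiv:2609.09440 (2026).

\bibitem{Ma} Ma, Z.: \emph{Accuracy of the Tracy--Widom limits for the extreme eigenvalues in white Wishart matrices}, Bernoulli {\bf 18}, 322--359 (2012).

\bibitem{NV} Najnudel, J., Vir\'ag, B.: \emph{The bead process for beta ensembles}, Probab. Theory Relat. Fields {\bf 179}, 589--647 (2021).

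\bibitem{PY} Pillai, N., Yin, J.: \emph{Universality of covariance matrices}, Ann. Appl. Probab. {\bf 24}, 935--1001 (2014).

\bibitem{RRV} Ram\'irez, J., Rider, B., Vir\'ag, B.: \emph{Beta ensembles, stochastic Airy spectrum, and a diffusion}, J. Amer. Math. Soc. {\bf 24}, 919--944 (2011).

\bibitem{Rum} Rumanov, I.: \emph{Classical integrability for beta-ensembles and general Fokker--Planck equations}, J. Math. Phys. {\bf 56}, 013508 (2015).

\bibitem{SX} Schnelli, K., Xu, Y.: \emph{Convergence rate to the Tracy--Widom laws for the largest eigenvalue of sample covariance matrices}, Ann. Appl. Probab. {\bf 33}, 677--725 (2023).

\bibitem{Stein} Stein, C.: \emph{A bound for the error in the normal approximation to the distribution of a sum of dependent random variables}, Proc. Sixth Berkeley Symp. Math. Statist. Probab. {\bf 2}, 583--602 (1972).

\bibitem{Tik} Tikhomirov, A. N.: \emph{On the convergence rate in the central limit theorem for weakly dependent random variables}, Theory Probab. Appl. {\bf 25}, 790--809 (1980).

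\bibitem{Tre} Trevisan, D.: \emph{Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients}, Electron. J. Probab. {\bf 21}(22) (2016).

\bibitem{VV} Valk\'o, B., Vir\'ag, B.: \emph{The many faces of the stochastic zeta function}, Geom. Funct. Anal. {\bf 32}, 1160--1231 (2022).

\bibitem{Wang} Wang, H.: \emph{Quantitative universality for the largest eigenvalue of sample covariance matrices}, arXiv:1912.05473 (2019).

\end{thebibliography}
\end{document}
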